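\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newtheorem*{thm*}{Theorem}
\newtheorem*{prop*}{Proposition}
\newtheorem*{lem*}{Lemma}
\theoremstyle{definition}
\newtheorem*{defn*}{Definition}
\theoremstyle{remark}
\newtheorem*{rems*}{Remarks}
\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathbb A}
\newcommand{\cO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\fX}{\mathfrak X}
\newcommand{\tH}{\widetilde H}
\newcommand{\Ha}{H_{\mathrm{alg}}}
\newcommand{\Hf}{H_{\mathrm{for}}}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sht}{Sht}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Nrd}{Nrd}
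\DeclareMathOperator{\Ram}{Ram}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}

\title[A higher congruence subgroup property]{A higher congruence subgroup property for cocompact lattices over function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every cocompact lattice in $\SL_n(\F_q(\!(t)\!))$ with $n\geq3$, we prove that the adelic group acts trivially on completed mod $p$ cohomology below the top degree, where $p$ divides $q$. For a class of division algebras that includes those of Cartwright--Steger, we deduce that congruence subgroups have the mod $p$ cohomology of their congruence completions in this range. The proof algebraizes formal cohomology classes on moduli spaces of shtukas that need not be proper.
\end{abstract}

\maketitle
\tableofcontents

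\section*{Introduction}
The congruence subgroup problem asks how much of an arithmetic group is visible in its congruence quotients. It has a cohomological form in every degree. Let $F$ be a global function field of characteristic $p$, let $v$ be a place, and let $G$ be an anisotropic group over $F$ with $G_{F_v}\cong\SL_n$, where $n\geq3$. Write $\A^v$ for the adeles away from $v$. For each compact open subgroup $K$ of $G(\A^v)$, the group $\Gamma_K=G(F)\cap K$ is a cocompact lattice in $\SL_n(F_v)$. Up to commensurability, every cocompact lattice arises in this way \cite{Ven}.

The group $\Gamma_K$ acts on a building of dimension $n-1$. Garland \cite{Gar} and Casselman \cite{Cas} proved that $H^i(\Gamma_K,\mathbb Q)$ vanishes for $0<i<n-1$. This fails with $\F_p$-coefficients, because $K$ has cohomology of its own. The higher congruence subgroup problem at $p$ asks whether this is the only reason, that is, whether
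\begin{equation*}\label{eq:res}
H^i(K,M)\longrightarrow H^i(\Gamma_K,M)\tag{$\dagger$}
\end{equation*}
is bijective for $i<n-1$ and all finite $K$-modules $M$ of $p$-power order. The defect is measured by the completed cohomology
\[
\tH^i=\textstyle\varinjlim_K H^i(\Gamma_K,\F_p).
\]

In degree one, $\tH^1$ is the group of $\F_p$-valued characters of the congruence kernel. There the classical strategy is to prove that the kernel is central and then to compute it. Anisotropic groups of type $A$ are the main case where the classical proofs of centrality break down; see \cite{PR}, and see \cite{Rap} for recent progress when infinitely many places are inverted. In higher degrees, Calegari--Emerton \cite{CE} proved the analogue of centrality for $\SL_n(\mathbb Z)$ in a stable range, and Calegari \cite{Cal} related the resulting groups to $K$-theory. Their method is homological stability, which is unavailable for anisotropic groups.

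Our main result is the analogue of centrality for all of the above lattices.

\begin{thmA}
The group $G(\A^v)$ acts trivially on $\tH^i$ for all $i<n-1$.
\end{thmA}

Next we carry out the computation for inner forms. Let $D$ be a central division algebra of degree $n$ over $F$, and write $\Ram$ for its set of ramified places.

\begin{thmB}
Let $G=\SL_1(D)$, and assume that every local invariant of $D$ is $0$ or $\pm1/n$. Then $\tH^i=0$ unless $i$ is $0$ or $n-1$. For all $K$ and $M$, the map \eqref{eq:res} is bijective for $i<n-1$ and injective for $i=n-1$.
\end{thmB}

This applies to the algebra over $\F_q(t)$ with invariants $1/n$ and $-1/n$ at $0$ and $\infty$. That algebra underlies the lattices of Cartwright--Steger \cite{CS} and the explicit Ramanujan complexes of Lubotzky--Samuels--Vishne \cite{LSV}. For levels prime to $\Ram$, we can allow more general invariants.

\begin{thmC}
Let $G=\SL_1(D)$, and assume that $D_x$ is a division algebra for all $x$ in $\Ram$. Let $K$ be a compact open subgroup of $G(\A^{v,\Ram})$, and put $\Gamma_K=G(F)\cap K$. Then \eqref{eq:res} is bijective for $i<n-1$ and injective for $i=n-1$.
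\end{thmC}

\begin{rems*}\hfill
\begin{enumerate}
\item The hypothesis of Theorem C is automatic if $n$ is prime or if $\#\Ram=2$.
\item For outer forms and for the remaining division algebras, we prove Theorem A but not the vanishing of $\tH^i$. We say nothing about the nonabelian part of the congruence kernel.
\end{enumerate}
\end{rems*}

Here is the idea behind Theorem A. Consider $G$-shtukas with one leg, bounded by the highest coroot. When the leg is at $v$, the basic locus $Z$ of their moduli space is uniformized by $\Gamma_K$. Hence a class $c$ in $H^i(\Gamma_K,\F_p)$ gives a class on the formal completion along $Z$. If this formal class is algebraic, we can move the leg to any other place $x$. There we use the uniformization morphism of Arasteh Rad--Hartl \cite{AH}, in the form with deep level structure given by Li-Huerta \cite{LH}. It maps connected families of local shtukas at $x$ into the moduli space, and their monodromy must fix $c$. This monodromy normally generates $G(F_x)$.

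The difficulty is algebraization, because the moduli space need not be proper. By Lau's criterion \cite{Lau}, it is never proper when $G=\SL_1(D)$ and $\#\Ram=2$. Compactifications for $D$-shtukas are constructed in \cite{Comp}, but we use no information about the boundary. We cut out $Z$ by a chain of Hasse invariants, in the spirit of Boxer \cite{Box} and Goldring--Koskivirta \cite{GK}. Each one is defined only on the zero locus of the previous one. Even so, the chain forces the formal cohomology of powers of an ample bundle to grow slowly in degrees $0<i<\dim Z$. Formal classes are therefore killed by many algebraic sections, which reduces algebraization to degree zero. There we compare two volumes. Counting sections in this way goes back to Siegel, and to Hartshorne \cite{Har} in formal geometry; see also \cite{HM,SGA2}.

Theorems B and C then follow from vanishing results for $G(F)$ and for the adelic group. The first comes from the Chevalley--Warning theorem. The second uses theorems of Schlichting \cite{Sch} and Kelly--Morrow \cite{KM}. At ramified places we also compare the Lubin--Tate and Drinfeld towers, as Barthel--Schlank--Stapleton--Weinstein \cite{BSSW} do in characteristic zero.

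\subsection*{Outline}
In \S1, we prove the algebraization theorem. In \S2, we introduce the moduli spaces, and in \S3 we construct their Hasse invariants. Theorem A is proved in \S4. In \S5, we prove the vanishing results, and in \S6 we deduce Theorems B and C.

\subsection*{Notation}
Cohomology has $\F_p$-coefficients unless others are shown. It is \'etale for spaces and continuous for topological groups. A \emph{diagram} $Y_\bullet$ consists of spaces $Y_J$ for nonempty $J\subseteq\mathbb Z/n$, with compatible maps $Y_J\to Y_{J'}$ for $J'\subseteq J$. We put $R\Gamma(Y_\bullet,-)=R\lim_J R\Gamma(Y_J,-)$. If a map of such systems of complexes is bijective on the cohomology of each term in degrees less than $r$, then the same holds for the limit.

\section{Algebraizing formal cohomology classes}
This section compares algebraic and formal cohomology near a proper subscheme of a quasi-projective scheme. We first bound the formal cohomology. We then treat degree zero, and finally reduce the higher degrees to it.

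\subsection{}\label{ss:alg}
Let $O$ be a complete discrete valuation ring with uniformizer $\pi$ and algebraically closed residue field $k$. A subscript $\eta$ denotes the generic fiber. Let $X$ be a normal Cohen--Macaulay scheme that is flat and quasi-projective over $O$ of pure relative dimension $d$. Let $\omega$ be an ample line bundle on $X$.

\begin{defn*}
Let $0<m<d$. A \emph{chain} is a sequence
\[
X\otimes k=X_0\supseteq X_1\supseteq\dots\supseteq X_m=Z
\]
in which $X_a$ is the zero scheme of a nonzerodivisor $h_a\in H^0(X_{a-1},\omega^{d_a})$ with $d_a>0$, and $Z$ is proper over $k$.

The chain \emph{lifts asymptotically} if the following holds. For every $a$, every reduced irreducible component $Y$ of $X_{a-1}$, and every $\epsilon>0$, there are $N>0$ and $f\in H^0(X,\omega^N)$ with $f|_Y\neq0$ and
\[
\tfrac1N\dv(f|_Y)\geq\tfrac{1-\epsilon}{d_a}\dv(h_a|_Y)
\]
as cycles with rational coefficients.
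\end{defn*}

Fix a chain. Then $Z$ is Cohen--Macaulay of pure dimension $r=d-m$. Write $\fX$ for the completion of $X$ along $Z$. For a coherent sheaf $\cF$ defined near $Z$, put
\[
\Ha^j(\cF)=\textstyle\varinjlim_U H^j(U_\eta,\cF),\qquad \Hf^j(\cF)=H^j(\fX,\widehat\cF)[\frac1\pi],
\]
where $U$ runs over open neighborhoods of $Z$ in $X$. Both are $\delta$-functors of $\cF_\eta$. The natural map between them is injective for $j=0$, by Krull's intersection theorem.

\begin{thm*}
Assume that the chain lifts asymptotically and that $\cF_\eta$ is locally free. Then $\Ha^j(\cF)\to\Hf^j(\cF)$ is bijective for $j<r$.
\end{thm*}

The proof occupies the rest of this section. We may assume that $X$ is integral and that $Z$ is nonempty.

\subsection{}\label{ss:growth}
Let $Z'$ be a union of connected components of $Z$, and let $\fX'$ be the completion of $X$ along it. Put $\vol(Z')=(\omega^r\cdot Z')/d_1\cdots d_m$.

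\begin{lem*}
For $j<r$, the $O$-module $H^j(\fX',\omega^N)$ is finitely generated. As $N\to\infty$, its rank is at most $\vol(Z')N^d/d!+o(N^d)$ if $j=0$, and it is $O(N^{m-1})$ if $j>0$.
\end{lem*}
\begin{proof}
Let $b^j_a(N)$ be the dimension of $H^j$ of $\omega^N$ on the completion of $X_a$ along $Z'$. Serre duality gives $b^j_m(N)=0$ for $j<r$ and $N\ll0$. Serre vanishing gives $b^j_m(N)=0$ for $j>0$ and $N\gg0$. Also $b^0_m(N)\sim(\omega^r\cdot Z')N^r/r!$.

The structure sheaf of the completion of $X_{a-1}$ is $h_a$-adically complete. By descending induction on $a$, we get
\[
b^j_{a-1}(N)\leq\sum_{e\geq0}b^j_a(N-ed_a)\qquad(j<r).
\]
The sums are finite, so no $\varprojlim^1$ term occurs. This proves the stated bounds for $b^j_0(N)$. Finally, $H^j(\fX',\omega^N)$ is derived $\pi$-complete, and its reduction modulo $\pi$ has dimension at most $b^j_0(N)$.
\end{proof}

\subsection{}\label{ss:zero}
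Choose $\epsilon$ with $(1-\epsilon)^m>\frac12$, and choose a section $f$ as in Definition \ref{ss:alg} for each of the finitely many $Y$. Embed $X$ in a projective space over $O$ using sections of some $\omega^e$ that include a power of each $f$. Write $\overline X$ for the closure. Write $R$ for the homogeneous coordinate ring of $\overline X_\eta$, graded by multiples of $e$.

\begin{lem*}
The map $\Ha^0(\omega^N)\to\Hf^0(\omega^N)$ is bijective for all $N$.
\end{lem*}
\begin{proof}
For a cycle on $X_0$, let $\deg$ be the degree of its closure with respect to $\frac1e\cO(1)$. A power of $f$ extends to a section of $\cO(1)$, so $\deg Y\geq\frac{1-\epsilon}{d_a}\deg\dv(h_a|_Y)$. Summing over $Y$ with multiplicities gives $\deg[X_{a-1}]\geq\frac{1-\epsilon}{d_a}\deg[X_a]$. Since $\overline X$ is flat, the degree $\delta$ of $\overline X_\eta$ satisfies
\[
\delta\geq\deg[X_0]\geq(1-\epsilon)^m\vol(Z)>\tfrac12\vol(Z).
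\]
We have $\dim R_N\sim\delta N^d/d!$ for $N$ divisible by $e$.

For each connected component $Z'$ of $Z$, the space $R_N$ injects into $H^0(\fX',\omega^N)[\frac1\pi]$. Lemma \ref{ss:growth} gives $\vol(Z')>\frac12\vol(Z)$, so $Z$ is connected. As $X$ is normal and excellent, $\bigoplus_N H^0(\fX,\omega^N)$ is therefore a domain.

Let $s$ be a nonzero homogeneous element of this domain. Choose a nonzero algebraic section $s'$ such that $e$ divides the degree of $ss'$. The sum $R+Rss'$ cannot be direct, by Lemma \ref{ss:growth} and the inequality $2\delta>\vol(Z)$. Hence $s$ is a ratio of two algebraic sections. The maps $\cO_{X,z}\to\cO_{\fX,z}$ are faithfully flat, so this ratio is regular at every point $z$ of $Z$.
\end{proof}

\subsection{}\label{ss:surj}
We now cut by sections that kill a given class.

\begin{lem*}
The map $\Ha^j(\omega^N)\to\Hf^j(\omega^N)$ is surjective for all $N$ and all $j<r$.
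\end{lem*}
\begin{proof}
Call a graded $R$-module \emph{small} if its Hilbert function is $O(N^{m-1})$. The annihilator of a homogeneous element of a small module cuts out a subset of $\overline X_\eta$ of dimension at most $m-1$, hence of codimension at least $r+1$. Since $X_\eta$ is Cohen--Macaulay, any homogeneous sequence in $R$ of length at most $r$ that is regular on $X_\eta$ can be prolonged by an element of this annihilator.

Let $s_1,\dots,s_t$ be such a sequence, scaled to extend over $X$. Let $W_t\subseteq X$ be its zero scheme, and put $M^j_t=\bigoplus_N\Hf^j(\omega^N|_{W_t})$. The module $M^j_0$ is small for $0<j<r$ by Lemma \ref{ss:growth}. The long exact sequences for multiplication by the $s_a$ then show that:
\begin{enumerate}
\item $M^j_t$ is small if $j>0$ and $j+t<r$;
\item the cokernel of $M^0_0\to M^0_t$ is small if $t<r$.
\end{enumerate}
We prove by induction on $j$ that every homogeneous $c\in M^j_t$ with $j+t<r$ is algebraic.

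Suppose that $j=0$. By (2) and Lemma \ref{ss:zero}, we can prolong the sequence by two elements $s,s'$ such that $b=sc$ and $b'=s'c$ are algebraic. Then $s'b=sb'$ on $W_t\cap U_\eta$ for some $U$. By regularity, $b=sc'$ for an algebraic section $c'$. Multiplication by $s$ is injective on $M^0_t$, so $c=c'$.

Suppose that $j>0$. By (1), we can prolong the sequence by an element that kills $c$. Then $c$ is the boundary of an element of $M^{j-1}_{t+1}$, which is algebraic by induction.
\end{proof}

\subsection{}
We can now finish.
\begin{proof}[Proof of Theorem \ref{ss:alg}]
Since $\omega$ is ample, there are exact sequences of vector bundles
\[
0\to\cF_\eta\to\mathcal P\to\mathcal Q\to0
\]
on $U_\eta$ in which $\mathcal P$ is a sum of powers of $\omega$. We can arrange for a given class $c\in H^j(U_\eta,\cF)$ with $j>0$ to die in $H^j(U_\eta,\mathcal P)$. Indeed, $U_\eta$ is covered by finitely many affine nonvanishing loci of sections of powers of $\omega$, and a power of each such section kills $c$.

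We induct on $j<r$. Injectivity is known for $j=0$. For $j>0$, write $c$ as the boundary of a class in $\Ha^{j-1}(\mathcal Q)$. Bijectivity in degree $j-1$ for $\mathcal P$ and $\mathcal Q$ shows that $c$ vanishes if its formal image does.

Surjectivity in degree $j$ now follows from the four lemma. We use surjectivity for $\mathcal P$ from Lemma \ref{ss:surj}, injectivity for $\mathcal Q$, and the result in degree $j-1$.
\end{proof}

\section{Recollections on moduli of shtukas}
We set up a diagram of moduli spaces that contains the quotient of the building. We then record the properties of the basic locus and of the determinant bundle that we need.

\subsection{}\label{ss:sht}
Let $C$ be the smooth proper curve with function field $F$, and let $\F_q$ be its field of constants. Choose a parahoric model $\cG$ of $G$ over $C$. Label the vertices of a chamber in the building of $G(F_v)$ by $\mathbb Z/n$. Let $P_J$ be the parahoric subgroup fixing the face $J$. Let $\cG_J$ be the model that agrees with $\cG$ away from $v$ and corresponds to $P_J$ at $v$. For a vertex $j$, we have $\cG_j|_{\cO_v}\cong\SL_n$.

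Let $\mathfrak n$ be an effective divisor prime to $v$, and let $\Gamma(\mathfrak n)\subseteq\cG(C\smallsetminus v)$ be the principal congruence subgroup. We always take $\mathfrak n$ large enough for $\Gamma(\mathfrak n)$ to act freely on the building. Let $B_J$ be the finite set of $\cG_J$-bundles on $C$ with level $\mathfrak n$ structure. Harder's theorem $H^1(F,G)=1$, Lang's theorem, and strong approximation give
\[
B_J=\Gamma(\mathfrak n)\backslash G(F_v)/P_J.
\]
The building is contractible, so $H^*(B_\bullet)=H^*(\Gamma(\mathfrak n))$.

Put $k=\overline\F_q$, and let $O$ be the completed local ring of $C_k$ at a point $\bar v$ above $v$. Let $\zeta\in C(O)$ be the tautological point, and let $\tau$ denote pullback by the $q$-Frobenius of a test scheme. Put $\theta=(1,0,\dots,0,-1)$.

\begin{defn*}
The stack $\Sht_J$ over $O$ classifies $\cG_J$-bundles $\cE$ with level $\mathfrak n$ structure, together with an isomorphism $\varphi:\tau\cE\to\cE$ away from the graph of $\zeta$. We require that $\varphi$ respect the level structure, and that the induced modification of $\cG_j$-bundles have relative position at most $\theta$ for each $j\in J$.
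\end{defn*}

For a vertex $j$, this is a separated Deligne--Mumford stack, locally of finite type \cite[Proposition 5.6]{LH}. \'Etale locally it is the Schubert variety $\Gr_{\leq\theta}$ over $O$ \cite{ArH}. Hence it is flat, normal, and Cohen--Macaulay of relative dimension $2n-2$ \cite{Fal}. For $j\in J$, the map $\Sht_J\to\Sht_j$ is projective, and it is finite \'etale on generic fibers. The locus where $\varphi$ has no pole is $B_J\times\Spec O$.

\subsection{}\label{ss:basic}
On the special fiber of $\Sht_j$, completing at $\bar v$ gives a local shtuka \cite[Lemma 5.12]{LH}. Let $z$ be a uniformizer at $v$. At a $k$-point, the local shtuka is a free $k[\![z]\!]$-module $\cL$ of rank $n$ with a $\tau^{\deg v}$-linear automorphism $\Phi$ of $\cL[\frac1z]$ and a $\Phi$-invariant trivialization of $\det\cL$.

Let $Z_J$ be the locus in the special fiber of $\Sht_J$ where all slopes of $\Phi$ vanish. It contains $B_J$, and it is the preimage of $Z_j$ for each $j\in J$.

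\begin{lem*}
The locus $Z_j$ is closed and proper, of dimension at most $n-1$. Every class in $H^i(B_\bullet)$ extends to $H^i(Z_\bullet)$.
\end{lem*}
\begin{proof}
At a point of $Z_j$, the lattice $\cL+\Phi\cL+\dots+\Phi^{n-1}\cL$ is $\Phi$-stable \cite[Proposition 2.17]{RZ}. So there is a $\Phi$-stable lattice with the same determinant as $\cL$, at uniformly bounded distance from $\cL$. Replacing $\cL$ by it produces a point of $B_j$.

Consequently $Z_j$ is the image of finitely many projective subschemes of the affine Deligne--Lusztig variety $X_{\leq\theta}(1)$. The latter has dimension $\langle\rho,\theta\rangle=n-1$ \cite{GHKR}.

Over $C\smallsetminus v$, every point of $B_j$ is isomorphic to the trivial shtuka with its trivial level structure. The automorphism group of the latter is $\Gamma(\mathfrak n)$. Hence trivializations over $C\smallsetminus v$ form a $\Gamma(\mathfrak n)$-torsor on $Z_J$ for the h-topology, compatibly in $J$. \'Etale cohomology with finite coefficients satisfies h-descent, so we obtain a map $H^i(\Gamma(\mathfrak n))\to H^i(Z_\bullet)$. On $B_J$ the torsor is $G(F_v)/P_J$, so this map is a section of restriction.
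\end{proof}

\subsection{}\label{ss:ample}
Fix a vertex $j$. By \cite[Proposition 2.2]{AH}, there is a vector bundle $V$ on $C$ with trivial determinant and a closed embedding $\cG_j\to\SL(V)$ with quasi-affine quotient. Let $\cV$ be the vector bundle attached to $\cE$ and $V$, and put
\[
\omega=\det R\Gamma(C,\cV)^{-1}.
\]
Since $\det\cV$ is trivial, twisting $\cV$ by a relative divisor on $C_O$ does not change $\omega$.

\begin{lem*}
If $\mathfrak n$ is enlarged enough at any chosen place other than $v$, then $Z_j$ has an open neighborhood $X$ in $\Sht_j$ that is quasi-projective over $O$ and on which $\omega$ is ample.
\end{lem*}
\begin{proof}
Take a quasi-compact neighborhood at the initial level, and let $X$ be its preimage at level $\mathfrak n$. The bundles $\cV$ form a bounded family. Choose a divisor $A$ such that each $\cV(A)$ is globally generated and has no $H^1$.

For $\deg\mathfrak n$ large, a bundle $\cV$ with its level structure is determined by the subspace $H^0(\cV(A))\subseteq H^0(V(A)|_{\mathfrak n})$. This is because two quotients of a trivial bundle in a bounded family agree once they agree along a long enough divisor. We get a monomorphism from the stack of these bundles with level structure to a Grassmannian, and $\cO(1)$ pulls back to $\omega$.

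The map from $X$ to that stack is quasi-affine, because $\SL(V)/\cG_j$ is quasi-affine and $\varphi$ has bounded poles. Hence $X$ is quasi-affine over the Grassmannian.
\end{proof}

The conclusion persists at higher levels, since the transition maps are finite \'etale.

\section{Hasse invariants}
Keep $X$, $\omega$, and $Z=Z_j$ as in \ref{ss:ample}. We construct a chain that ends in $Z$ and lifts asymptotically. Both the chain and its lifts come from the Pl\"ucker coordinates of iterates of $\varphi$.

\subsection{}\label{ss:newton}
Consider a $k$-point of $X$ outside $Z$. Mazur's inequality and the Hodge--Newton decomposition \cite[1.4.1 and 1.6.1]{Kat} give
\[
\cL=\cL_-\oplus\cL_0\oplus\cL_+,
\]
with ranks $\alpha$, $n-\alpha-\beta$, $\beta$ and slopes $-1/\alpha$, $0$, $1/\beta$, for some $\alpha,\beta\geq1$. The outer summands are, up to duality, the Dieudonn\'e modules of one-dimensional formal $\cO_v$-modules. Hence $(\alpha,\beta)$ determines the local shtuka up to isomorphism, and
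\[
\Phi^\alpha\cL_-=z^{-1}\cL_-,\qquad\Phi^\beta\cL_+=z\cL_+.
\]
Uniqueness includes the trivialization of $\det\cL$, since the determinant maps the automorphisms of $\cL_+$ onto $\cO_v^\times$.

Write $\nu$ for the slope cocharacter and $U_\nu$ for the reduced Newton stratum. Let $Y_a$ be the union of $Z$ and the strata with $\alpha+\beta\geq a+2$. It is closed, by semicontinuity of Newton polygons. Also $Y_0$ is the whole special fiber, and $Y_{n-1}=Z$.

Put $\ell_0=n!\deg v$. Below, $\ell$ is a positive multiple of $\ell_0$, and $\ell'=\ell/\deg v$. On $U_\nu$, the lattices $\cL$ and $\Phi^{\ell'}\cL$ have relative position exactly $\ell'\nu$.

\subsection{}\label{ss:plucker}
Let $A_\ell=\sum_{i<\ell}\tau^i(\zeta)$, a relative divisor on $C_O$ with special fiber $\ell'v$. There is a constant $c$, independent of $\ell$, such that the $\ell$-th iterate of $\varphi$ gives inclusions
\[
\cV(-cA_\ell)\subseteq\tau^\ell\cV\subseteq\cV(cA_\ell).
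\]
View $\cW=\cV(cA_\ell)/\cV(-cA_\ell)$ as a vector bundle on $X$. Its rank is $2w$, where $w$ is proportional to $\ell$. The image of $\tau^\ell\cV$ is a subbundle of rank $w$ with determinant $\omega^{1-q^\ell}$. So we get a section
\[
p_\ell\in H^0\bigl(X,\textstyle\bigwedge^w\cW\otimes\omega^{q^\ell-1}\bigr).
\]

Choose a monotone sequence of divisors on $C_O$ from $cA_\ell$ to $-cA_\ell$ whose special fibers are the successive multiples of $v$. It defines a decreasing filtration on $\cW$, and hence a filtration $\Fil$ on $\bigwedge^w\cW$.

At a point of the special fiber where $\cL$ and $\Phi^{\ell'}\cL$ have relative position $\mu$, the filtration degree of $p_\ell$ is
\[
e(\mu)=e(0)-\tfrac12\deg v\sum_\chi\langle\chi,\mu\rangle^2.
\]
Here $\chi$ runs over the weights of $V$. This function is strictly decreasing for the dominance order.

Fix $\nu$, and put $e=e(\ell'\nu)$. On the reduced closure $\overline U_\nu$, the section $p_\ell$ lies in $\Fil^e$. Write $u_\ell$ for its image in $\Fil^e/\Fil^{e+1}$, which vanishes nowhere on $U_\nu$.

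On $U_\nu$, consider the images of $\tau^\ell\cV\cap z^i\cV$ in $z^i\cV/z^{i+1}\cV\cong\cV|_v$. The line spanned by $u_\ell$ is the tensor product of their determinants. By \ref{ss:newton}, these images are the steps of a filtration on $\cV|_v$ that does not depend on $\ell$. Each nontrivial step occurs a number of times proportional to $\ell$. Hence there is a line bundle $\cM$ on $U_\nu$ such that $u_\ell$ trivializes $\omega^{q^\ell-1}\otimes\cM^{\ell/\ell_0}$ for all $\ell$. Therefore
\[
t_\ell=u_\ell/u_{\ell_0}^{\ell/\ell_0}\quad\text{trivializes }\omega^{N_\ell},\qquad N_\ell=q^\ell-1-\tfrac{\ell}{\ell_0}(q^{\ell_0}-1).
\]

Put $t=t_{2\ell_0}$ and $N=N_{2\ell_0}>0$. The line $\omega^{q-1}$ is the relative determinant of $\cV$ and $\tau\cV$, so it depends functorially on the local shtuka. So do the $t_\ell$. All $k$-points of $U_\nu$ have isomorphic local shtukas, so the function $t_\ell^N/t^{N_\ell}$ on $U_\nu$ is constant.

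\subsection{}\label{ss:order}
Let $\kappa$ be an algebraically closed field over $k$. Consider a map $\Spec\kappa[\![\varpi]\!]\to\overline U_\nu$ that sends the generic point into $U_\nu$ and the closed point outside $U_\nu$.

\begin{lem*}
We have $\lim_{\ell\to\infty}q^{-\ell}\ord(u_\ell)=\ord(t)/N$, and this number is positive.
\end{lem*}
\begin{proof}
Extend $\cM$ over $\kappa[\![\varpi]\!]$ by saturating the filtration on $\cV|_v$. Then $\cM^{\ell/\ell_0}$ is a subbundle of $\Fil^e/\Fil^{e+1}$, and \ref{ss:plucker} gives
\[
\ord(u_\ell)=\tfrac{N_\ell}{N}\ord(t)+\tfrac{\ell}{\ell_0}\ord(u_{\ell_0}).
\]
This computes the limit.

The Newton point of the closed point differs from $\nu$. Hence for some multiple $\ell_1$ of $\ell_0$, the relative position $\mu$ of $\cL$ and $\Phi^{\ell_1'}\cL$ at the closed point is strictly less than $\ell_1'\nu$.

Let $\ell>\ell_1$, and work modulo $\varpi^{q^{\ell-\ell_1}}$. The pullback of our family by $\tau^{\ell-\ell_1}$ is then constant. So the last $\ell_1'$ factors of $\Phi^{\ell'}$ form a modification lying in $\Gr_{\leq\mu}$. The remaining factors form a modification lying in $\Gr_{\leq(\ell'-\ell_1')\nu}$, as this holds over $\kappa[\![\varpi]\!]$.

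By convolution, $\Phi^{\ell'}$ lies in the Schubert variety of $(\ell'-\ell_1')\nu+\mu$, which is strictly less than $\ell'\nu$. On that reduced scheme, $p_\ell$ lies in $\Fil^{e+1}$. Thus $\ord(u_\ell)\geq q^{\ell-\ell_1}$, and the limit is positive.
\end{proof}

\subsection{}\label{ss:chain}
We now verify the hypotheses of Theorem \ref{ss:alg}.

\begin{prop*}
After shrinking $X$ around $Z$, there is a chain of length $n-1$ that lifts asymptotically and whose last term has support $Z$.
\end{prop*}
\begin{proof}
Suppose that $X_{a-1}$ has been constructed and has support $Y_{a-1}$. The open subset $Y_{a-1}\smallsetminus Y_a$ is the disjoint union of the strata with $\alpha+\beta=a+1$. Suitable powers of their sections $t$ together trivialize a positive power of $\omega$ on it.

By Lemma \ref{ss:order}, this trivialization $h$ extends to the normalization of $Y_{a-1}$ and vanishes above $Y_a$. Here we set $h=0$ on components contained in $Y_a$. Locally, the algebra $\cO_{Y_{a-1}}[h]$ is finite over $\cO_{Y_{a-1}}$ and agrees with it away from $Y_a$. Moreover, $h$ is nilpotent modulo every power of the ideal of $Y_a$. So a power of $h$ is a section on $Y_{a-1}$. A further $p$-power of it lifts to the nilpotent thickening $X_{a-1}$. Take $h_a$ to be this lift.

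The scheme $X_0$ is Cohen--Macaulay of dimension $2n-2$, and $\dim Z\leq n-1$. Hence $h_1,\dots,h_{n-1}$ are nonzerodivisors at the points of $Z$. Shrink $X$ so that they are nonzerodivisors everywhere.

Now let $Y$ be an irreducible component of $X_{a-1}$. Its generic point lies in some $U_\nu$ with $\alpha+\beta=a+1$. Choose $c'$ such that $\cV^\vee\otimes\omega^{c'}$ is a quotient of a vector bundle pulled back from $C$. The dual of each quotient of $\cW$ by a step of its filtration is a twist of the restriction of $\cV^\vee$ to a divisor finite over $O$. It therefore becomes globally generated after tensoring with $\omega^{c'}$.

The dual of $(\bigwedge^w\cW)/\Fil^{e+1}$ is a sum of images of $w$-fold tensor products of these duals. So it becomes globally generated after tensoring with $\omega^{c'w}$. Pair one of its global sections with $p_\ell$, choosing it so that the result is nonzero on $Y$. We obtain
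\[
f\in H^0(X,\omega^{q^\ell-1+c'w})
\]
with $\ord(f)\geq\ord(u_\ell)$ along every prime divisor of the normalization of $Y$. Since $w=O(\ell)$, Lemma \ref{ss:order} shows that $f$ satisfies the inequality of Definition \ref{ss:alg} for large $\ell$.
\end{proof}

\section{Triviality of the adelic action}
Our aim here is Theorem A. We first extend classes from the building to the generic fiber of the moduli spaces. We then pull them back to explicit families of local shtukas at another place.

\subsection{}\label{ss:extend}
Let $\mathfrak n$ be large enough for Lemma \ref{ss:ample} to hold at every vertex. Put $E=O[\frac1\pi]$.

\begin{prop*}
Let $i<n-1$ and $c\in H^i(\Gamma(\mathfrak n))$. There is a diagram of open subschemes $U_J\subseteq\Sht_{J,\eta}$ containing $B_J$, and a class $\tilde c\in H^i(U_\bullet)$ whose restriction to $B_\bullet\times\Spec\overline E$ is $c$.
\end{prop*}
\begin{proof}
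Let $\fX_J$ be the completion of $\Sht_J$ along $Z_J$. Choose $j\in J$. By Proposition \ref{ss:chain}, Theorem \ref{ss:alg} applies with $r=n-1$ to the pushforward of $\cO_{\Sht_J}$ to $\Sht_j$. The higher direct images are $\pi$-power torsion. Using the theorem on formal functions and then taking the limit over $J$, we get
\[
\textstyle\varinjlim H^i(U_\bullet,\cO)\xrightarrow{\ \sim\ }H^i(\fX_\bullet,\cO)[\frac1\pi].
\]
Here $U_\bullet$ runs over the generic fibers of diagrams of neighborhoods of $Z_\bullet$. The isomorphism commutes with Frobenius.

By Lemma \ref{ss:basic}, $c$ extends to $H^i(Z_\bullet)=H^i(\fX_\bullet)$. Its image in $H^i(\fX_\bullet,\cO)$ is fixed by Frobenius. So it comes from a Frobenius-fixed class in some $H^i(U_\bullet,\cO)$. The Artin--Schreier sequence lifts this to a class $\tilde c\in H^i(U_\bullet)$. The restriction of $\tilde c$ has the same image as $c$ in $H^i(B_\bullet)\otimes\overline E$, so it equals $c$.
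\end{proof}

\subsection{}\label{ss:family}
Fix a place $x\neq v$. Choose an embedding of the abstract field $E$ into a complete algebraically closed valued field $L$ whose absolute value induces $x$ on $F$.

From now on $z$ is a uniformizer at $x$, $q_x$ is the size of the residue field, and $\sigma=\tau^{\deg x}$. We write $\zeta\in\cO_L$ for the value of $z$ at the leg, and we choose $\varpi$ with $\varpi^2=\zeta$.

Let $\Lambda$ be $\cO_L\langle s\rangle$ or $\cO_L\langle s^{\pm1}\rangle$, and let $S$ be its adic generic fiber. An element $g\in\cG(\Lambda[\![z]\!][\frac1{z-\zeta}])$ defines a tower of finite \'etale torsors
\[
S_m=\{u\in\cG(\cO_S[z]/z^m):g\sigma(u)=u\}\longrightarrow S.
\]

\begin{lem*}
We can choose $\Lambda$, $g$, and $s_0\in S(L)$ such that:
\begin{enumerate}
\item $g\equiv1$ modulo $\varpi$, and $g(s_0)=1$;
\item over $S$, the relative position of $g$ at $z=\zeta$ is at most $\theta$;
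\item the monodromy group $\Pi\subseteq\cG(\cO_x)$ of the tower at $s_0$ lies in no proper closed normal subgroup of $G(F_x)$.
\end{enumerate}
\end{lem*}
\begin{proof}
Suppose that $G_{F_x}$ is isotropic. Then it is $\SL_a(\Delta)$ for a division algebra $\Delta$ and some $a\geq2$, or it is an isotropic special unitary group. In either case it contains a vector group $1+\mathfrak u$, where $\mathfrak u^2=0$ and $\mathfrak u\otimes L$ contains a matrix $\xi$ of rank one. Namely, take an elementary block, or the transvections attached to an isotropic vector.

Choose a basis of $\mathfrak u$ spanning a lattice whose vector group maps into $\cG$. Scale $\xi$ so that its coordinates are integral and one of them is $1$. Regard these coordinates as constant power series in $z$. Put
\[
\Lambda=\cO_L\langle s\rangle,\qquad s_0=0,\qquad g=1+\frac{\varpi s\xi}{z-\zeta}.
\]
Then (1) and (2) hold. Modulo $z$, the distinguished coordinate gives the connected cover $y^{q_x}-y=s/\varpi$. Hence $\Pi$ contains a nontrivial unipotent element. Proper normal subgroups of $G(F_x)$ are central, so (3) holds.

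Suppose that $G_{F_x}$ is anisotropic. Then it is $\SL_1(\Delta)$. Over $\cO_L[\![z]\!]$, the group $\cG$ becomes the group of matrices that are upper triangular modulo $z$. Put $\Lambda=\cO_L\langle s^{\pm1}\rangle$ and $s_0=1$. In the upper left $2\times2$ block, put
\[
g=1+\frac1{z-\zeta}\begin{pmatrix}\zeta(1-s)&\varpi(1-s)\\ z\varpi(1-s^{-1})&\zeta(1-s^{-1})\end{pmatrix}.
\]
This has determinant $1$ and a simple pole, so (1) and (2) hold.

The image of $g$ in the torus quotient $T$ of $\cG\otimes\F_{q_x}$ is the coroot $(s,s^{-1},1,\dots,1)$. So the image of $\Pi$ in
\[
T(\F_{q_x})=X_*(T)/(\sigma-1)X_*(T)
\]
is generated by the class of this coroot. Frobenius permutes the $n$ simple affine coroots transitively and preserves every subgroup of $T(\F_{q_x})$. Hence $\Pi$ surjects onto $T(\F_{q_x})$. The group $\SL_1(\Delta)$ is prosolvable with abelianization $T(\F_{q_x})$ \cite{Rie}, so (3) holds.
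\end{proof}

\subsection{}\label{ss:theta}
Write $\mathfrak n=\mathfrak n^x+mx$ with $\mathfrak n^x$ prime to $x$. Let $T_J$ be the profinite set obtained from $B_J$ by passing to infinite level at $x$.

Over $\Lambda/\varpi^a$, the product $h=g\sigma(g)\sigma^2(g)\cdots$ is finite and satisfies $g=h\sigma(h)^{-1}$. It is therefore a quasi-isogeny between the local shtuka $(\cG,g\sigma)$ and the trivial one. Using $h$, glue this local shtuka into each point of $T_J$. This is the uniformization morphism at $x$ of \cite[Proposition 5.13]{LH}.

We get compatible global shtukas of level $\mathfrak n^x$ over the rings $C^0(T_J,\Lambda/\varpi^a)$, where $C^0$ denotes continuous functions. They are locally constant for $a=1$. As in the proof of \cite[Theorem 5.16]{LH}, they algebraize to a shtuka over $C^0(T_J,\Lambda)$. After inverting $\varpi$, a level $mx$ structure on this shtuka is a point of $S_m$.

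The leg is now the generic point of $C$, so we obtain a map of diagrams of diamonds
\[
\Theta:T_\bullet\times S_m\longrightarrow(\Sht_{\bullet,\eta}\otimes_E L)^\Diamond.
\]
The points of $S_m$ above $s_0$ are the pairs $(s_0,\gamma)$ with $\gamma\in\cG(\cO_x/z^m)$. At such a point, $\Theta$ is the projection $T_\bullet\to B_\bullet$ followed by translation by $\gamma$.

\subsection{}\label{ss:central}
Let $\Sigma$ be a finite set of places not containing $v$. Put $\tH^i_\Sigma=\varinjlim H^i(\Gamma(\mathfrak n))$, where $\mathfrak n$ runs over divisors prime to $\Sigma$ and $v$. Theorem A is the case $\Sigma=\varnothing$ of the following result.

\begin{thm*}
The group $G(\A^{v,\Sigma})$ acts trivially on $\tH^i_\Sigma$ for $i<n-1$.
\end{thm*}
\begin{proof}
The action is smooth, so it suffices to treat $G(F_x)$ for each $x\notin\Sigma\cup\{v\}$. By Lemma \ref{ss:family}(3), it suffices to show that every $\gamma\in\Pi$ fixes every class $c$.

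Represent $c$ at a large level $\mathfrak n$, and take $U_\bullet$ and $\tilde c$ from Proposition \ref{ss:extend}. The points $(s_0,1)$ and $(s_0,\gamma)$ lie on one connected component $S^0$ of the smooth curve $S_m$.

For $b\in T_J$, consider the set of points of $\{b\}\times S^0$ that $\Theta$ sends outside $U_J$. It is Zariski closed and misses these two points, so it is a finite set of classical points. The union of these sets over $b$ and $J$ is closed in $S^0$, since $T_J$ is compact.

An arc joining our two points in the Berkovich space of $S^0$ contains no other classical point. Hence there is a connected quasi-compact open $S'\subseteq S^0$ that contains both points and satisfies $\Theta(T_\bullet\times S')\subseteq U_\bullet$.

By continuity of \'etale cohomology,
\[
R\Gamma(T_\bullet\times S')=R\Gamma(T_\bullet)\otimes R\Gamma(S').
\]
The restriction of $\Theta^*\tilde c$ to any $L$-point of $S'$ is its component in $H^i(T_\bullet)\otimes H^0(S')=H^i(T_\bullet)$. Restricting to our two points shows that $\gamma c=c$ in $H^i(T_\bullet)$, and hence in $\tH^i_\Sigma$.
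\end{proof}

\section{Cohomology of rational and adelic points}
Theorem A reduces the computation of $\tH^i$ to questions about $G(F)$ and the adelic group. We answer these for $G=\SL_1(D)$. From now on, $D_x$ is assumed to be a division algebra for all $x\in\Ram$.

\subsection{}\label{ss:rational}
We begin with the discrete group $G(F)$. The operators used below are given by the kernel of the Godement--Jacquet zeta integral.

\begin{prop*}
For $i>0$, every class $c\in H^i(G(F))$ vanishes on $\Gamma(\mathfrak n)$ for some $\mathfrak n$ prime to $\Ram$.
\end{prop*}
\begin{proof}
Fix a sheaf of maximal orders in $D$. A \emph{lattice} means a nonzero coherent right submodule of $D$. For a divisor $A$ on $C$, let $\mathcal B(A)$ be the simplicial complex whose simplices of type $J$ are the increasing chains of lattices $(\cE_j)$, indexed by the integers whose class lies in $J$, with
\[
\cE_{j+n}=\cE_j(v),\qquad\Nrd\cE_j=\cO(A+jv).
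\]
This is a disjoint union of copies of the building. They are permuted transitively by $G(F)$, and the stabilizer of each contains some $\Gamma(\mathfrak n)$ with $\mathfrak n$ prime to $\Ram$.

Stabilizers of simplices are finite subgroups of $D^\times$, so they have order prime to $p$. Thus the finite-dimensional complex $\mathcal C(A)$ of invariant cochains computes the equivariant cohomology of $\mathcal B(A)$. The class $c$ gives a class $c_A\in H^i(\mathcal C(A))$. It suffices to find an $A$ and a $D^\times$-conjugate $c'$ of $c$ such that $c'_A=0$.

For $A'\leq A$, send a simplex $\cE_\bullet$ of $\mathcal B(A)$ to the sum of all simplices $\cE'_\bullet\subseteq\cE_\bullet$ of the same type in $\mathcal B(A')$. We claim that modulo $p$ this is a chain map that preserves augmentations.

The number of sublattices with a given norm is a product of Gaussian binomial coefficients, so it is $1$ modulo $p$. Next, suppose that all terms of $\cE'_\bullet$ are given except those in the class of $j$. Let $a<j<b$ be the neighboring indices. By Morita equivalence at $v$, the choices of $\cE'_j$ are the subspaces of dimension $j-a$ in $(\cE'_b\cap\cE_j)/\cE'_a$. This space has dimension at least $(b-a)-(b-j)=j-a$. So the number of choices is again $1$ modulo $p$, which proves the claim. The induced map $\mathcal C(A')\to\mathcal C(A)$ therefore sends $c'_{A'}$ to $c'_A$ for every $c'$.

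Let $f\in\mathcal C^i(0)$ be a cocycle representing $c_0$. For $y\in H^0(\cO(A))$, define $f_y\in\mathcal C^i(A)$ by
\[
f_y(\cE_\bullet)=\sum_{\cE'_\bullet}\frac{f(\cE'_\bullet)}{\#\operatorname{Stab}(\cE'_\bullet)}\,\#\{\delta\in D:\delta\cE'_\bullet\subseteq\cE_\bullet,\ \Nrd\delta=y\}.
\]
The sum runs over $G(F)$-orbits of simplices of $\mathcal B(0)$ of the same type as $\cE_\bullet$.

If $y\neq0$, choose $\delta\in D^\times$ with reduced norm $y$. It identifies $\mathcal B(0)$ with $\mathcal B(-\dv y)$. By the above, $f_y$ is then a cocycle representing $c'_A$, where $c'$ is the conjugate of $c$ by $\delta$. If $y=0$, only $\delta=0$ contributes, so $f_0$ is constant on the simplices of each type.

Cochains that are constant on each type form the cochain complex of a simplex, which is acyclic in degree $i$. So the class map on cocycles extends to a linear map $\mathcal C^i(A)\to H^i(\mathcal C(A))$ that kills them. Let $\Psi(y)$ be the image of $f_y$ under this map. Then $\Psi(0)=0$, and it remains to find another zero of $\Psi$.

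Take $A=nbv$ with $b$ large. Twisting by $\cO(bv)$ identifies $\mathcal C(A)$ with $\mathcal C(0)$, so the target of $\Psi$ has dimension independent of $b$. Put
\[
Q=H^0(\cO(A)),\qquad W=\{\delta:\delta\cE'_\bullet\subseteq\cE_\bullet\},
\]
and take dimensions over $\F_p$. By Riemann--Roch, $\dim W\geq n\dim Q-e$ for a constant $e$ independent of $b$ and of the two simplices.

Let $\psi(y)\in\F_p$ be the number of $\delta\in W$ with $\Nrd\delta=y$. For any monomial $P$ on $Q$ with $n\deg P<(p-1)\dim W$, we have
\[
\sum_{y\in Q}\psi(y)P(y)=\sum_{\delta\in W}P(\Nrd\delta)=0.
\]
If $\prod y_a^{k_a}$ is a monomial of highest degree in the reduced polynomial of $\psi$, then the left side is nonzero for $P=\prod y_a^{p-1-k_a}$. Hence $\deg\psi\leq(p-1)e/n$.

Thus $\Psi$ consists of a bounded number of polynomials of bounded degree on $Q$. Since $\dim Q\to\infty$, the Chevalley--Warning theorem gives a nonzero zero of $\Psi$ for large $b$.
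\end{proof}

\subsection{}\label{ss:adelic}
Let $\A'$ be the restricted product of the $F_x$ over any set of places.

\begin{prop*}
For every discrete $\F_p$-vector space $Q$ with trivial action, we have $H^j(\SL_n(\A'),Q)=0$ for $0<j<n$.
\end{prop*}
\begin{proof}
We use two results.
\begin{enumerate}
\item If $R$ is a commutative local ring with infinite residue field, then $H_j(\SL_n(R),\mathbb Z)\to H_j(\SL(R),\mathbb Z)$ is bijective for $j<n$ \cite[Theorem 1.5]{Sch}.
\item Let $R$ be a local $\F_p$-algebra whose cotangent complex is a flat module and which satisfies the Cartier isomorphism. Then $K_j(R)$ has no $p$-torsion, and $K_j(R)/p$ embeds in $\Omega^j_R$ \cite[Theorem 2.1]{KM}.
\end{enumerate}

Let $T$ be a profinite set, and put $R_T=C^0(T,\A')$. Let $R$ be the colimit of the direct factors $eR_T$ along an ultrafilter of idempotents $e$. Given $f\in R_T$, let $e$ be the idempotent supported at the pairs $(b,x)$ with $|f(b)|_x\geq1$. Then $f$ is invertible in $eR_T$, and $1-f$ is invertible in $(1-e)R_T$. Hence $R$ is local. It contains $F$, so its residue field is infinite.

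For a separating element $z\in F$, we have $\A'=\bigoplus_{a<p}z^a(\A')^p$ topologically. So $R=\bigoplus_{a<p}z^aR^p$, and $R$ is reduced. Thus $F\to R$ is flat and relatively perfect. It follows that (2) applies and that $\Omega^1_R=R\,dz$. Hence $K_j(R)$ is uniquely $p$-divisible for $j\geq2$.

The simply connected space $B\SL(R)^+$ is therefore $\F_p$-acyclic. By (1), we get $H_j(\SL_n(R),\F_p)=0$ for $0<j<n$.

The same vanishing holds for every direct factor of $R_T$, by induction on $j$. Indeed, by compactness a class vanishes on each factor of some finite product decomposition. The mixed K\"unneth terms vanish by induction.

Finally, work on the site of second countable profinite sets with finite open covers. The bar complex of the sheaf $\SL_n(\A')$ has homology $\F_p$ in degree $0$ and no homology in degrees $1,\dots,n-1$. Each power of $\SL_n(\A')$ is a disjoint union of profinite sets, so it has no higher cohomology with coefficients in $Q$. Applying $R\mathrm{Hom}(-,Q)$ to the bar complex therefore gives the complex of continuous cochains, and the result follows.
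\end{proof}

\subsection{}\label{ss:division}
We transfer this vanishing to the ramified places of Theorem B.

\begin{prop*}
If $D_x$ has invariant $\pm1/n$, then $H^j(\SL_1(D_x))=0$ for $0<j<n$.
\end{prop*}
\begin{proof}
Let $L$ be a complete algebraically closed extension of $F_x$, with pseudouniformizer $\varpi$. Put $H=\SL_n(F_x)$, and let $\Omega\subseteq\mathbb P^{n-1}_L$ be Drinfeld's space. The isomorphism of the two towers \cite{FGL}, with determinant fixed, gives an isomorphism of v-stacks
\[
[\mathbb P^{n-1}_L/\SL_1(D_x)]\cong[\Omega/H].
\]
The $\cO^+/\varpi$-cohomology of the left side is almost isomorphic to $H^*(\SL_1(D_x))\otimes\cO_L/\varpi$. It suffices to show that the cohomology of the right side is almost zero in degrees $0<j<n$.

Let $\widehat\Omega$ be the standard semistable model over $\cO_x$. The dual complex of its special fiber is the building. All intersections of components are products of iterated blowups of projective spaces along smooth centers \cite{Mus}. The Mayer--Vietoris resolution and d\'evissage give $R\Gamma(\widehat\Omega,\cO\otimes Q)=Q$ for every $\cO_x$-module $Q$ killed by a power of $z$. After base change to $\cO_L$, we obtain
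\[
R\Gamma([\widehat\Omega/H],\cO/\varpi^a)=R\Gamma(H,\cO_L/\varpi^a).
\]
By Proposition \ref{ss:adelic}, this has no cohomology in degrees $0<j<n$.

The affine open subset attached to a chamber covers $[\widehat\Omega/H]$. Each term of its \v Cech nerve is a finite disjoint union of products of a profinite set with a semistable affine formal scheme. Let $R^\bullet$ be the cosimplicial ring of functions on this nerve. Then $R^\bullet/\varpi^a$ computes the cohomology just displayed.

The perfected generic fibers form an affinoid perfectoid \v Cech nerve for $[\Omega/H]$. So its $\cO^+/\varpi$-cohomology is almost computed by
\[
R^\bullet_{\mathrm{perf}}/\varpi=\textstyle\varinjlim_a R^\bullet/\varpi^{p^a},
\]
where the transition maps are Frobenius. This complex has no cohomology in degrees $0<j<n$.
\end{proof}

\section{Applications}
We combine the last two sections to prove Theorems B and C. Keep the assumptions of \S5. Let $\Sigma\subseteq\Ram$ contain every ramified place whose invariant is not $\pm1/n$, and put $H=G(\A^{v,\Sigma})$.

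\subsection{}\label{ss:vanish}
First we compute the completed cohomology.

\begin{thm*}
We have $\tH^i_\Sigma=0$ unless $i$ is $0$ or $n-1$.
\end{thm*}
\begin{proof}
The groups $G(F_x)$ for $x\in\Sigma$ are compact. So $G(F)\cap P_J$ is a cocompact lattice in $H$. The groups $\tH^i_\Sigma$ are the cohomology of a complex with terms
\[
\bigoplus_{\#J=i+1}C^0\bigl((G(F)\cap P_J)\backslash H,\F_p\bigr).
\]
In particular, they vanish for $i\geq n$. Shapiro's lemma and the action of $G(F)$ on the building give a spectral sequence
\[
H^a(H,\tH^b_\Sigma)\Longrightarrow H^{a+b}(G(F)).
\]

Let $0<i<n-1$, and suppose inductively that $\tH^b_\Sigma=0$ for $0<b<i$. Then we have an exact sequence
\[
H^i(G(F))\longrightarrow(\tH^i_\Sigma)^H\longrightarrow H^{i+1}(H).
\]
The first map is zero by Proposition \ref{ss:rational}. The group $H$ is the product of $\SL_n(\A^{v,\Ram})$ and finitely many groups as in Proposition \ref{ss:division}. So the last term vanishes by Propositions \ref{ss:adelic} and \ref{ss:division}. The middle term is all of $\tH^i_\Sigma$ by Theorem \ref{ss:central}. Hence $\tH^i_\Sigma=0$.
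\end{proof}

\subsection{}
Finally, we descend to finite level.
\begin{proof}[Proof of Theorems B and C]
Take $\Sigma=\varnothing$ for Theorem B and $\Sigma=\Ram$ for Theorem C. If $M$ is killed by $p$, we have the Hochschild--Serre spectral sequence
\[
H^a(K,\tH^b_\Sigma\otimes M)\Longrightarrow H^{a+b}(\Gamma_K,M).
\]
Theorem \ref{ss:vanish} shows that \eqref{eq:res} is bijective for $i<n-1$ and injective for $i=n-1$. The five lemma extends this to all $M$ of $p$-power order.
\end{proof}

\end{document}
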